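# The Bethe–Sommerfeld conjecture for strips of arbitrary period and width

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Schrödinger operator with a smooth periodic potential in a planar strip has only finitely many spectral gaps, whatever the period and the width. This was previously known only when the period is less than about one fifth of the width. More precisely, at every large energy $\lambda$ there are at least $\lambda^{1/2-\varepsilon}$ Bloch waves. We treat the strip as a matrix Hill operator and count the resonances between branches of its Lyapunov function, using bounds for integer points on surfaces.

## 1. Introduction

Let $\Omega=\mathbb R\times(0,d)$, and let $V\in C^\infty(\overline\Omega)$ be real with $V(x+2T,y)=V(x,y)$. Let $H=-\Delta+V$ in $L^2(\Omega)$, with a Dirichlet or a Neumann condition on each boundary line.

For $\tau\in\mathbb R/\mathbb Z$, let $H_\tau$ be the operator on one period cell with the Floquet condition $u(x+2T,y)=e^{2\pi i\tau}u(x,y)$. The number of Bloch waves at energy $\lambda$ is
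$$\mathfrak b(\lambda)=\sum_{\tau\in\mathbb R/\mathbb Z}\dim\ker(H_\tau-\lambda).$$
A point $\lambda$ lies in the spectrum of $H$ if and only if $\mathfrak b(\lambda)>0$.

### Previous results

The Bethe–Sommerfeld conjecture asserts that a multidimensional periodic operator has finitely many gaps. For smooth potentials on $\mathbb R^n$, $n\ge2$, it is a theorem of Parnovski [Pa]. In a strip there is only one quasimomentum, as on the line, where infinitely many gaps are typical. To our knowledge, the best results for the Dirichlet strip are these.

- Beeken [Be] proved the conjecture for $T/d<1/16$.
- Borisov [Bo] proved it for $T/d<\xi_0\approx0.10121$, for all bounded symmetric periodic perturbations. For other ratios he reduced it to a lower bound for certain oscillatory series, which he left open.

Both follow the method of Dahlberg and Trubowitz [DT]. The corresponding question for point interactions in a strip was raised in [EGST].

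### The new result

**Theorem 1.** *Let $T,d>0$ be arbitrary and let $H$ be as above. For every $\varepsilon>0$,*
$$\mathfrak b(\lambda)\ge\lambda^{1/2-\varepsilon}\qquad\text{for all sufficiently large }\lambda .$$
*In particular, the spectrum of $H$ contains a half-line and has finitely many gaps. The same holds for smooth periodic potentials on the cylinder $\mathbb R\times(\mathbb R/2d\mathbb Z)$.*

There is no smallness, genericity or arithmetic assumption. The exponent $1/2$ is optimal, as $V=0$ shows. As in [Pa], the potential is smooth; we make no claim about merely bounded perturbations.

### The idea

Badanin, Brüning and Korotyaev [BBK] describe the spectrum of a $2\times2$ matrix Hill operator by a two-sheeted Lyapunov function. For period $2\pi$, write its branches as $\cos2\pi k_m(\lambda)$. A branch is monotone while it is analytic and lies in $(-1,1)$. It can leave that interval only at $\pm1$ or at a *resonance*, where it meets another branch. At high energy both events are located by
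$$k_m+k_{\tilde m}\in\mathbb Z,\tag{1}$$
a collision of a right-moving and a left-moving multiplier. A gap therefore requires all branches to collide at once. For finitely many channels this leads to conditions for finiteness of the number of gaps [CK, Ve].

A strip is a matrix Hill operator with about $\sqrt\lambda$ open channels. We compute almost all the $k_m$ to high accuracy (§2). Then (1) asks for integer points near a surface. For $V=0$ the surface is a quartic, and general bounds for integer points just fail to be useful. However, a positivity property of the second-order term keeps the perturbed surface away from every surface of degree at most four (§3). This gives a power saving in the number of collisions (§4). Finally, a signature count in the spirit of Krein's theory [YS] shows that the uncomputed channels are too few to close the others (§§5–6).

### Quoted results

Besides textbook facts, we use two theorems on integer points in $[-B,B]^3$. Their constants depend only on the degree and on $\varepsilon$.

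**(P)** (Bombieri–Pila [BP], Pila [Pi].) An irreducible algebraic curve of degree at least $2$ contains $O(B^{1/2+\varepsilon})$ such points.

**(S)** (Salberger [Sa, Theorem 7.2]; see also [Ma, Theorem 5.1].) Let $Q\in\mathbb Z[X_1,X_2,X_3]$ be irreducible of degree $\ell$. All but $O(B^{2/\sqrt\ell+\varepsilon})$ of these points on $Q=0$ lie on $O(B^{1/\sqrt\ell+\varepsilon})$ irreducible curves of degree $O(1)$.

Salberger states (S) for nonsingular points of geometrically integral surfaces. Singular points, and all rational points when the surface is not geometrically integral, lie on $O(1)$ further curves of bounded degree.

## 2. Approximate Bloch waves

We treat the strip until §7. Rescale so that the period is $2\pi$, and subtract a constant so that $V$ has mean zero. If $V$ does not depend on $x$, the theorem follows by separation of variables. **Assume from now on that $V$ depends on $x$.**

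Put
$$\lambda=R^2,\quad P=R^{1/1000},\quad \xi=\pi/d,\quad D=-i\partial_x,\quad A=-\Delta+V-\lambda .$$
An integer $N\ge3$, independent of $R$, is chosen in §6. Constants in $O(\cdot)$ and $\ll$ may depend on $V,d,N$, and $R$ is always large. Unmarked norms of functions are those of $L^2((0,2\pi)\times(0,d))$.

Let $U$ be the part of the Fourier series of $V$ in $x$ with frequencies $|p|\le P$. Each derivative of $U$ is $O(1)$, and $\|V-U\|_\infty\ll R^{-N}$.

For $b\in\{0,d\}$, let $\sigma_b=-1$ for a Dirichlet and $\sigma_b=1$ for a Neumann condition at $y=b$. The transverse frequencies are
$$\eta_m=\xi(m-\vartheta),\qquad m\ge1,\qquad \vartheta=(2+\sigma_0+\sigma_d)/4.$$
They satisfy $e^{2i\eta_md}=\sigma_0\sigma_d$. The orthonormal transverse modes $\varphi_m$ are multiples of $e^{i\eta_my}+\sigma_0e^{-i\eta_my}$.

Write
$$c(t)=\sqrt{1-t^2},\qquad s(t)=c(t)/t,\qquad t_m=\eta_m/R.$$
Call $t\in[P^{-2},1)$ **good** if
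$$|\sin(pd\,s(t))|\ge P^{-2}\quad\text{for all integers }1\le p\le2NP.$$
Let $\mathcal G$ be the set of $m$ for which $t_m$ is good. Since $|dt|\le|ds|/(1+s^2)$, each $p$ excludes $O(P^3)$ intervals of total length $O(P^{-2})$. Hence
$$\#\{m:\eta_m\le R+\sqrt R\}-|\mathcal G|\ll R/P.\tag{2}$$

If $t_0$ is good, the condition for $p=1$ gives $c(t_0)\gg P^{-2}$. On the complex disc $|t-t_0|\le P^{-8}$ we therefore have $|t|,|c(t)|\gg P^{-2}$ and $s(t)-s(t_0)=O(P^{-4})$. Let $\mathcal D$ be the union of these discs.

Extend $V$ evenly and $2d$-periodically in $y$, and write $V=\sum\hat V_{pq}e^{i(px+\xi qy)}$. For $p\ne0$ set
$$s_{pq}=-\xi q/p,\qquad \alpha_{pq}=|\hat V_{pq}|^2(1+s_{pq}^2)\ge0 .$$
The extension is Lipschitz, so $\sum\alpha_{pq}<\infty$.

**Lemma 2.** *There is a holomorphic function $\kappa$ on $\mathcal D$, real for real $t$, with the following properties.*

*(a) For $m\in\mathcal G$ put $k_m=R\kappa(t_m)$. There is $\psi_m=e^{ik_mx}(\varphi_m(y)+\rho_m(x,y))$ in $\operatorname{Dom}H_{k_m}$ such that, uniformly,*
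$$A\psi_m=O(R^{-N}),\qquad \rho_m,\ \partial_x\rho_m=O(R^{-0.9}).$$

*(b) On $\mathcal D$,*
$$\kappa=c-R^{-4}\frac{\beta}{c}+O(R^{-5}),\qquad \beta(t)=\frac{W(s(t))}{8t^2}=O(P^{28}),\tag{3}$$
*where, for a constant $C_V$,*
$$W(s)=C_V+\sum_{0<|p|\le P}\ \sum_{q\in\mathbb Z}\frac{\alpha_{pq}}{(s-s_{pq})^2}.\tag{4}$$

*Proof.* **The expansion.** We use the WKB ansatz
$$\psi=e^{ikx}\big(e^{i\eta y}a^++\sigma_0e^{-i\eta y}a^-\big),\qquad \eta=\eta_m,$$
with $a^\pm$ periodic in $x$. Put $s=k/\eta$ and $h=1/(2i\eta)$. On pairs $a=(a^+,a^-)$ define $(La)^\pm=(s\partial_x\pm\partial_y)a^\pm$. The equation $(-\Delta+U)\psi=(k^2+\eta^2+\mu)\psi$ and the boundary conditions hold if
$$La=h(-\Delta+U-\mu)a,\qquad a^+-a^-=-(1+\sigma_b)h\,\partial_y(a^++a^-)\ \text{ at }y=b.$$
Substitute $a=\sum h^ja_j$ and $\mu=\sum h^j\mu_j$, with $a_0^\pm=1$. With $u_j=a_j^++a_j^-$ and $v_j=a_j^+-a_j^-$, we obtain
$$La_{j+1}=(-\Delta+U)a_j-\sum_{i=0}^j\mu_ia_{j-i},\qquad v_{j+1}=-(1+\sigma_b)\partial_yu_j\ \text{ at }y=b.\tag{5}$$

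We solve (5) for $j<2N$ and for complex $s$ within $P^{-7/2}$ of some $s(t_0)$ with $t_0$ good. For such $s$ and $0<|p|\le2NP$,
$$|ps|\ll P^3,\qquad|\operatorname{Im}ps|\le1,\qquad|\sin pds|\ge P^{-2}/2.$$
Inductively, $a_j$ has $x$-frequencies $|p|\le jP$. At a frequency $p\neq0$, (5) is a pair of first-order ODEs with homogeneous solutions $e^{\mp ipsy}$. The two boundary conditions have determinant $\pm2i\sin pds$, so there is a unique solution. At $p=0$ there is one compatibility condition, which determines $\mu_j$. We fix the remaining additive constant by giving $u_{j+1}$ mean zero.

The solutions are holomorphic in $s$, and real for real $s$. For derivatives of order $l$ in $(x,y)$, induction gives
$$\partial^la_j=O(P^{9j+3l}),\qquad\mu_j=O(P^{9j+6}).\tag{6}$$
Indeed, each derivative costs at most $P^3$ by the ODE. One step costs $P^6$ for $\Delta$, $P^2$ for the determinant, and $P$ for the sum over frequencies.

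**The first coefficients.** Let $s$ be real, and let $\langle a\rangle$ be the mean of $(a^++a^-)/2$ over the cell. If $a^+=a^-$ on both boundary lines, then $\langle La\rangle=0$.

We have $v_1=0$ on the boundary, so $\mu_0=0$ and $La_1=U$. Equivalently,
$$\partial_yu_1+s\partial_xv_1=0,\qquad\partial_yv_1+s\partial_xu_1=2U.$$
On the boundary this gives $\partial_yu_1=0$, hence $v_2=0$ and $\partial_y^2v_1=2\partial_yU$. Therefore
$$\mu_1=-\langle\Delta a_1\rangle+\tfrac12\langle L(a_1^2)\rangle=0.$$
Next, $\partial_yu_2+s\partial_xv_2=(-\Delta+U)v_1$, so $\partial_yu_2=-2\partial_yU$ on the boundary. Thus $\langle La_3\rangle$ and $\langle\Delta a_2\rangle$ are boundary integrals independent of $s$. Averaging (5) for $j=2$ gives $\mu_2=\langle Ua_2\rangle+\text{const}$. Moreover,
$$\langle Ua_2\rangle=-\langle a_1La_2\rangle=\langle a_1\Delta a_1\rangle-\tfrac13\langle L(a_1^3)\rangle=-\langle|\nabla a_1|^2\rangle .$$
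The functions $a_1^+(x,y)$ and $a_1^-(x,-y)$ glue to a continuous doubly periodic solution of $(s\partial_x+\partial_y)a=U$. Parseval's identity now shows that $W:=-\mu_2$ has the form (4). This extends to complex $s$ by analyticity.

**The quasimomentum.** For $t\in\mathcal D$ and $h=1/(2iRt)$, let
$$E(s,t)=\sum_{j<2N,\ j\text{ even}}h^j\mu_j(s)=\frac{W(s)}{4R^2t^2}+O(P^{50}R^{-4}).$$
Here $W=O(P^{24})$ by (6). By Rouché's theorem, the equation
$$\kappa^2=c(t)^2-R^{-2}E(\kappa/t,t)$$
has exactly one root with $|\kappa-c(t)|<P^{-8}$. The root is holomorphic in $t$, real for real $t$, and equal to $c+O(P^{30}R^{-4})$. Substituting this back, with Cauchy's estimate for $dW/ds$, gives (3).

**The error.** Take $k=k_m$, $a=\sum_{j\le2N}h^ja_j$ and $\mu=\sum_{j<2N}h^j\mu_j$. Since $h$ is imaginary, $k^2+\eta^2+\operatorname{Re}\mu=\lambda$. By (6), the error in the differential equation is $O(P^6(P^{11}/R)^{2N})$.

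Dirichlet conditions hold exactly. On a Neumann side, $\partial_y\psi=e^{i(kx+\eta b)}h^{2N}\partial_yu_{2N}$. We remove this defect by subtracting $\chi_b(y)\partial_y\psi(x,b)$, where $\chi_b$ is a fixed smooth function with $\chi_b'(b)=1$ that vanishes near the other side.

The result lies in $\operatorname{Dom}H_{k_m}$ and satisfies $(A-i\operatorname{Im}\mu)\psi=O(R^{-N})$. Since $H_{k_m}$ is symmetric and $\|\psi\|\asymp1$, we get $\operatorname{Im}\mu=O(R^{-N})$. After multiplying $\psi$ by a constant, the bounds on $\rho_m$ follow from (6). ∎

In particular,
$$k_m=f(m)+O(R^{-2}),\qquad f(m)=\sqrt{R^2-\xi^2(m-\vartheta)^2},\qquad f''=-\frac{\xi^2}{Rc^3}.\tag{7}$$

## 3. The resonance surface is not close to a quartic

Put $t=\sin\phi$, so that $c=\cos\phi$ and $s=\cot\phi$. The operator
$$\mathcal L=\prod_{j=0}^6(\partial_\phi^2+j^2)$$
annihilates trigonometric polynomials of degree at most $6$.

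**Lemma 3.** *There is a compact interval $I\subset(0,1)$ of positive length, independent of $R$ and $N$, such that $\mathcal L[W(\cot\phi)]\ge1$ whenever $\sin\phi\in I$ is good.*

*Proof.* Since $V$ depends on $x$ and $\hat V_{p,-q}=\hat V_{pq}$, some pole $s_*=s_{pq}\ge0$ has weight $\alpha_*=\alpha_{pq}>0$.

In the variable $s$, the operator $\mathcal L$ has polynomial coefficients and leading term $(1+s^2)^{14}\partial_s^{14}$. For $|s-s_*|\le1$ and any real $z\ne s$, put $v=|s-z|^{-1}$. Then
$$\mathcal L(s-z)^{-2}\ge15!\,v^{16}-C\sum_{j=2}^{15}v^j\ge v^{16}-C_1,$$
with $C_1$ independent of $z$. All the weights in (4) are nonnegative, so
$$\mathcal LW\ge\alpha_*|s-s_*|^{-16}-C_1\sum\alpha_{pq}.$$
This is at least $1$ on $[s_*+\delta_0,s_*+2\delta_0]$ for a small fixed $\delta_0>0$. Let $I$ be the corresponding interval of $t$. ∎

The resonance surface is parametrized by
$$\Phi(t,\tilde t)=\big(t,\ \tilde t,\ \kappa(t)+\kappa(\tilde t)\big).$$
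For a polynomial $Q$, let $\|Q\|$ be the largest modulus of its coefficients. Put $j_0=6000$.

**Lemma 4.** *Let $t_0\in I$ and $\tilde t_0$ be good. Let $Q$ be a real polynomial in three variables with $\deg Q\le4$ and $\|Q\|=1$. Then some partial derivative of $Q\circ\Phi$ of order between $0$ and $j_0$ has modulus at least $R^{-6}$ at $(t_0,\tilde t_0)$.*

*Proof.* Suppose not. The function $Q\circ\Phi$ is holomorphic and $O(1)$ on the bidisc of radius $P^{-8}$ about $(t_0,\tilde t_0)$. On the concentric bidisc $\mathbb D$ of radius $P^{-9}$, Taylor's formula gives
$$Q\circ\Phi\ll R^{-6}+P^{-j_0}\ll R^{-6}.\tag{8}$$

A tilde on a function denotes evaluation at $\tilde t$. Let $\Phi_0=(t,\tilde t,c+\tilde c)$ and
$$F(t,\tilde t,z)=(z^2-c^2-\tilde c^2)^2-4c^2\tilde c^2 .$$
This quartic is monic in $z$ and is the minimal polynomial of $c+\tilde c$ over $\mathbb R(t,\tilde t)$. So, in degree at most $4$, the kernel of $Q\mapsto Q\circ\Phi_0$ is $\mathbb RF$. Write $Q=aF+Q_1$ with $Q_1$ in a fixed complement of $\mathbb RF$.

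The function $Q_1\circ\Phi_0$ is a trigonometric polynomial of degree at most $4$ in each of $\phi,\tilde\phi$, and its coefficient norm is comparable to $\|Q_1\|$. The real points of $\mathbb D$ cover a square of side $P^{-9}$ in these angles. Lagrange interpolation at nine equally spaced nodes in each angle gives
$$\|Q_1\|\ll P^{144}\sup_{\mathbb D}|Q_1\circ\Phi_0|.$$
By (3), $\Phi-\Phi_0=O(P^{30}R^{-4})$. Together with (8), this yields $\|Q_1\|\ll P^{174}R^{-4}$, and hence $|a|\asymp1$.

Now expand $Q\circ\Phi$ about $\Phi_0$. Since $\partial_zF\circ\Phi_0=8c\tilde c(c+\tilde c)$, equations (3) and (8) give
$$(c+\tilde c)(\tilde c\beta+c\tilde\beta)=\frac{R^4}{8a}\,Q_1\circ\Phi_0+O(R^{-1})\quad\text{on }\mathbb D.$$
Let $\mathcal T_j$ denote the trigonometric polynomials in $\phi$ of degree at most $j$. For fixed real $\tilde t$ we have $(c+\tilde c)c\tilde\beta\in\mathcal T_2$, so
$$(c+\tilde c)\beta\in\mathcal T_4+O(P^2/R).$$
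Use this for $\tilde t=\tilde t_0$ and for $\tilde t=\tilde t_0+P^{-9}$, and subtract. The two values of $\tilde c$ differ by $\gg P^{-11}$, so $\beta\in\mathcal T_4+O(P^{13}/R)$. Thus
$$W(\cot\phi)=8\beta\sin^2\phi\in\mathcal T_6+O(P^{13}/R)$$
on the complex disc $|\phi-\arcsin t_0|\le P^{-9}/2$. Cauchy's estimates give $\mathcal LW=O(P^{139}/R)=o(1)$ at its centre. This contradicts Lemma 3. ∎

## 4. There are few collisions

**Proposition 5.** *There is an absolute integer $N_0\ge2$, in particular independent of $N$, such that only $O(R^{0.97})$ integer triples $(m,\tilde m,n)$ satisfy*
$$m,\tilde m\in\mathcal G,\qquad t_m\in I,\qquad|k_m+k_{\tilde m}-n|\le R^{-N_0}.$$

*Proof.* Call these triples *collisions*. For each of them, $(t_m,t_{\tilde m},n/R)$ lies within $R^{-N_0}$ of $\Phi(t_m,t_{\tilde m})$.

**Step 1: no three collisions are collinear.** By (7), a collision satisfies $n=f(m)+f(\tilde m)+O(R^{-2})$. In particular, distinct collisions have distinct pairs $(m,\tilde m)$. The Hessian of $f(m)+f(\tilde m)$ is at most $-\xi^2/R$ times the identity. At the middle one of three collinear lattice points, this function therefore exceeds the linear interpolation of the outer values by at least $\xi^2/(2R)$. This is incompatible with the error $O(R^{-2})$.

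**Step 2: an auxiliary polynomial.** Cover the pairs of good points by $O(P^{18})$ squares of half-side $P^{-9}$, each centred at a pair of good points. Fix one square, with centre $(t_0,\tilde t_0)$. We apply the determinant method of [BP] to points near a surface, as in [HB].

Consider the $S=\binom{\ell_0+3}{3}$ monomials of degree at most $\ell_0$ in $(m,\tilde m,n)$. Evaluate them at any $S$ collisions over the square. The resulting determinant is an integer.

After division by $R^{\ell_0}$, each monomial differs by $O(R^{-N_0})$ from the value of a bounded holomorphic function on the bidisc of radius $P^{-8}$. Expand these functions in $P^8(t-t_0)$ and $P^8(\tilde t-\tilde t_0)$, which have modulus at most $1/P$ on the square. Only choices of $S$ distinct Taylor monomials contribute to the determinant. Their degrees sum to at least $S^{3/2}/10$ when $S$ is large. So the integer determinant is
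$$\ll R^{\ell_0S}\big(P^{-S^{3/2}/10}+R^{-N_0}\big).$$
Choose an absolute $\ell_0$ with $S^{1/2}>10^4\ell_0$, and require $N_0>\ell_0S$. Then all these determinants vanish. Hence a nonzero integer polynomial of degree at most $\ell_0$ vanishes at every collision over the square. We treat its irreducible factors separately.

**Step 3: factors of degree at least five.** Apply (S) with $B\ll R$. Each line contains at most two collisions by Step 1, and (P) applies to the other curves. The factor therefore vanishes at
$$O\big(R^{2/\sqrt5+\varepsilon}+R^{1/\sqrt5+1/2+\varepsilon}\big)=O(R^{0.95})$$
collisions.

**Step 4: factors of degree at most four.** Write the factor as a polynomial $Q$ in $(t_m,t_{\tilde m},n/R)$, normalized by $\|Q\|=1$. Let $G$ be a Taylor polynomial of $Q\circ\Phi$ at the centre of the square. Choose its degree, independently of $R$, so that all derivatives of $G-Q\circ\Phi$ up to order $j_0+1$ are $O(R^{-N_0})$ on the doubled square. By Cauchy's estimates, the derivatives of $G$ up to that order are bounded there by $R^{49}$.

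Put $\epsilon_j=R^{-100\cdot3^{j_0-j}}$ for $0\le j\le j_0$, and require $N_0>100\cdot3^{j_0}$. Let $u=(t_m,t_{\tilde m})$ come from a collision on $Q=0$. Then $|G(u)|<\epsilon_0$. By Lemma 4, there is a least $j\in[1,j_0]$ such that some derivative of $G$ of order $j$ has modulus at least $\epsilon_j$ at $u$. Thus a derivative $G_1$ of order $j-1$ satisfies
$$|G_1(u)|<\epsilon_j^3,\qquad|\partial G_1(u)|\ge\epsilon_j$$
for a coordinate derivative $\partial$. Within distance $2\epsilon_j^2$ of $u$ in that direction, $|\partial G_1|\ge\epsilon_j/2$. So $G_1$ has a zero within $2\epsilon_j^2\le2R^{-200}$ of $u$.

All the points $u$ therefore lie within $2R^{-200}$ of $O(1)$ real algebraic curves of bounded degree. By Bézout's theorem, the part of these curves in the doubled square consists of $O(1)$ points, segments and convex arcs. Cut them into $O(R^{3/4})$ pieces whose length and total turning are at most $R^{-3/4}$.

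The $2R^{-200}$-neighbourhood of a piece lies in a rectangle with sides $O(R^{-3/4})$ and $O(R^{-3/2})$. In the coordinates $(m,\tilde m)$, this rectangle has diameter $O(R^{1/4})$ and area $o(1)$. Its lattice points are therefore collinear, as in Jarník's argument [Ja].

Suppose three collisions lie over one rectangle. Write their first two coordinates as $z$, $z+i_1v$, $z+i_2v$, with $v\in\mathbb Z^2$ and integers $0<i_1<i_2\ll R^{1/4}$. Let $n_0,n_1,n_2$ be their third coordinates. Between good points $|f''|\ll P^6/R$, so (7) gives
$$i_2(n_1-n_0)-i_1(n_2-n_0)\ll R^{1/4}\cdot R^{1/2}P^6/R=o(1).$$
This integer vanishes, contradicting Step 1. So the factor vanishes at $O(R^{3/4})$ collisions over the square.

Summing over factors and squares gives $O(P^{18}R^{0.95})=O(R^{0.97})$. ∎

## 5. Flux and spectral flow

For $H^2$ functions on the cell that satisfy the conditions at $y=0,d$, define the flux form
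$$J_x(u,v)=\frac12\int_0^d\big(Du\,\bar v+u\,\overline{Dv}\big)(x,y)\,dy .$$
Integration by parts in $y$ gives $\partial_xJ_x(u,v)=\frac i2\int_0^d(Au\,\bar v-u\,\overline{Av})\,dy$.

Let $u\in\operatorname{Dom}H_\tau$ and $v\in\operatorname{Dom}H_{\tilde\tau}$. Averaging in $x$, and using $J_{2\pi}(u,v)=e^{2\pi i(\tau-\tilde\tau)}J_0(u,v)$, we obtain
$$J_0(u,u)=\frac{\langle Du,u\rangle}{2\pi}+O(\|Au\|\|u\|),\qquad|J_0(u,v)|\ll\frac{\|Au\|\|v\|+\|u\|\|Av\|}{\operatorname{dist}(\tau-\tilde\tau,\mathbb Z)}.\tag{9}$$
We also have
$$\|Du\|^2\le\langle Au,u\rangle+2R^2\|u\|^2.\tag{10}$$

Next let $u=\sum_{m\in\mathcal G}\gamma_me^{i\theta_mx}\psi_m$ with $\theta_m\in[-1,1]$, and let $|\gamma|$ be the Euclidean norm. By Lemma 2 and Cauchy–Schwarz, the terms $\rho_m$ contribute $O(R^{-0.4}|\gamma|)$ to $u$ and $O(R^{0.6}|\gamma|)$ to $Du$. The $\varphi_m$ are orthonormal and $k_m\gg RP^{-2}$. Hence, for every $x$,
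$$\|u(x,\cdot)\|_{L^2(0,d)}=(1+o(1))|\gamma|,\qquad J_x(u,u)\ge R^{0.9}|\gamma|^2.\tag{11}$$

Let $\mathcal N(\tau)$ be the number of eigenvalues of $H_\tau$ below $\lambda$. Let $\mathcal E(\tau,\nu)$ be the spectral subspace of $H_\tau$ for $[\lambda-\nu,\lambda+\nu]$. Let $n(\tau,\nu)$ be the largest dimension of a subspace of $\mathcal E(\tau,\nu)$ on which the form of $D-1$ is negative definite.

The next lemma takes the place of the monotonicity of the Lyapunov function.

**Lemma 6.** *Let $0<\nu\le1$ and $\zeta=\nu R^{-3}$. Suppose that on an $r$-dimensional space $Y\subset\operatorname{Dom}H_\tau$,*
$$\|Au\|\le\nu R^{-10}\|u\|,\qquad\langle Du,u\rangle\ge3\|u\|^2.$$
*Then $\mathcal N(\tau-\zeta)-\mathcal N(\tau+\zeta)\ge r-n(\tau,\nu)$.*

*Proof.* Regard $A$ as $H_\tau-\lambda$, and write $\mathcal E=\mathcal E(\tau,\nu)$. Let $\operatorname{ind}$ denote the negative index of a form. Then $\mathcal N(\tau\pm\zeta)=\operatorname{ind}(A\pm2\zeta D+\zeta^2)$.

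Take $u\in\mathcal E$ and $v\in\mathcal E^\perp\cap\operatorname{Dom}H_\tau$, and put $[v]^2=\langle|A|v,v\rangle$. By (10),
$$\|Du\|\le2R\|u\|,\qquad\|v\|\le\nu^{-1/2}[v],\qquad\|Dv\|\le2R\nu^{-1/2}[v].$$
The cross term satisfies $4\zeta|\langle Du,v\rangle|\le\frac14[v]^2+64\zeta R^{-1}\|u\|^2$. It follows that the form of $A\pm2\zeta D+\zeta^2$ at $u+v$ differs from
$$\langle(A\pm2\zeta D)u,u\rangle+\langle Av,v\rangle$$
by at most $\zeta\|u\|^2+\frac12[v]^2$.

Let $Y_1$ be the orthogonal projection of $Y$ to $\mathcal E$. Projection changes a unit vector of $Y$ by at most $R^{-10}$. So $\dim Y_1=r$ and, using (10), on $Y_1$ we have $\|Au\|\le2\nu R^{-10}\|u\|$ and $\langle Du,u\rangle\ge2\|u\|^2$.

Let $\Pi$ be the orthogonal projection of $\mathcal E$ onto $Y_1$. On $\mathcal E$ put $A_1=(1-\Pi)A(1-\Pi)$, so that $\|A|_{\mathcal E}-A_1\|\le\zeta$. Let $B$ be the form of $2(D-1)$ on $\mathcal E$. If $n_*$ is the number of eigenvalues of $A$ below $-\nu$, the min–max principle gives
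$$\mathcal N(\tau-\zeta)\ge n_*+\operatorname{ind}(A_1-\zeta B),\qquad\mathcal N(\tau+\zeta)\le n_*+\operatorname{ind}(A_1+\zeta B).$$

The form $B$ is positive definite on $Y_1$, and $A_1Y_1=0$. So both forms split along $\mathcal E=Y_1\oplus Y_2$, where $Y_2$ is the $B$-orthogonal complement of $Y_1$. On $Y_1$ their indices are $r$ and $0$. On $Y_2$, subadditivity of the index gives
$$\operatorname{ind}(A_1+\zeta B)\le\operatorname{ind}(A_1-\zeta B)+n(\tau,\nu).$$
The lemma follows. ∎

To bound $n(\tau,\nu)$, we must exclude approximate solutions that carry almost no flux in either direction.

**Lemma 7.** *There is a set $\Sigma=\Sigma(\lambda)\subset\mathbb R/\mathbb Z$, contained in two arcs of length $O(R^{-1/2})$, and a number $K=K(\lambda)\ge R^{1/4}$ with the following property. Let $\tau\notin\Sigma$ and $R^{-N}\le\nu\le R^{-1}$. Let $w\in\operatorname{Dom}H_\tau$ satisfy*
$$\|w\|=1,\qquad\|Aw\|\le\nu,\qquad\langle Dw,w\rangle\le1.$$
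*Then $w_-=\mathbf 1_{(-\infty,-K]}(D)w$ satisfies $\|w_-\|\ge1/R$ and $\|Aw_-\|\ll\nu$.*

*Proof.* The operator $A_0=-\Delta-\lambda$ has eigenfunctions $e^{ikx}\varphi_m(y)$, $k\in\tau+\mathbb Z$, with eigenvalues $k^2+\eta_m^2-\lambda$. Let $m_0$ minimize $|\lambda-\eta_m^2|$, and put $\lambda_0=\lambda-\eta_{m_0}^2$. For $m\ne m_0$ we have $|\lambda-\eta_m^2|\ge\xi R/2$.

Choose $K\in\{R^{1/4},10R^{1/4}\}$ with $\lambda_0\notin[K^2/9,9K^2]$. Then
$$|k^2+\eta_m^2-\lambda|\gg R^{1/2}\quad\text{for }K/2\le|k|\le2K\text{ and all }m.$$
Let $\Pi_j$ project onto the frequencies with $\big||k|-K\big|\le jP$. Multiplication by $U$ shifts $k$ by at most $P$, so
$$\|\Pi_jw\|\ll R^{-1/2}\big(\nu+\|\Pi_{j+1}w\|\big)\qquad(1\le j\le2N).$$
Iteration gives $\|\Pi_1w\|\ll\nu$.

Split $w=w_-+w_0+w_+$ according to $k\le-K$, $|k|<K$ and $k\ge K$. The commutator of $U$ with each of these three projections vanishes on the range of $1-\Pi_1$. Hence $\|Aw_\pm\|\ll\nu$ and $\|Aw_0\|\ll\nu$.

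Since $\|A_0w_0\|\ll1$, the components of $w_0$ with $m\ne m_0$ have total norm $O(1/R)$. The remaining component $g(x)\varphi_{m_0}(y)$ therefore satisfies
$$\|(-\partial_x^2+V_0-\lambda_0)g\|_{L^2(0,2\pi)}\ll1/R,\qquad V_0(x)=\int_0^dV|\varphi_{m_0}|^2dy.\tag{12}$$
Suppose $\|w_0\|\ge1/2$. Then this scalar Hill operator, with quasimomentum $\tau$, has an eigenvalue within $O(1/R)$ of $\lambda_0$. Its Lyapunov function $\Lambda$, half the trace of the monodromy matrix, equals $\cos2\pi\tau$ at that eigenvalue.

The standard bound $|\Lambda(z)|\le Ce^{2\pi|\operatorname{Im}\sqrt z|}$ holds with $C$ depending only on $\|V\|_\infty$. By Cauchy's estimate, $\Lambda'=O(1)$ on $[-\|V\|_\infty-1,\infty)$. Therefore
$$|\cos2\pi\tau-\Lambda(\lambda_0)|\le C_2/R .$$
Define $\Sigma$ by this inequality. It is contained in two arcs of length $O(R^{-1/2})$.

For $\tau\notin\Sigma$ we thus have $\|w_0\|<1/2$. By (10),
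$$1\ge\langle Dw,w\rangle\ge K\|w_+\|^2-K\|w_0\|^2-2R\|w_-\|.$$
If $\|w_-\|<1/R$, the right side is at least $K(\frac12-R^{-2})-2$, a contradiction. ∎

## 6. Proof of Theorem 1 for the strip

Fix an integer $M>1000$ and take $N=31(N_0+M+1)$.

**Channels without collisions.** Let $\mathcal U$ be the set of $m\in\mathcal G$ such that $t_m\in I$, $k_m\notin\Sigma$ modulo $1$, and
$$\operatorname{dist}(k_m+k_{\tilde m},\mathbb Z)>R^{-N_0}\quad\text{for all }\tilde m\in\mathcal G.\tag{13}$$
For $t_m\in I$ we have $|f''|\asymp1/R$. Van der Corput's second derivative estimate gives $\sum_{t_m\in I}e^{2\pi ijf(m)}\ll(jR)^{1/2}$ for $j\ge1$. By the Erdős–Turán inequality with cutoff $R^{1/3}$, an arc of length $O(R^{-1/2})$ contains $O(R^{2/3})$ of these $f(m)$ modulo $1$. (See [KN] for both inequalities.)

By (7), the condition involving $\Sigma$ thus removes $O(R^{2/3})$ indices. Together with (2) and Proposition 5, this shows that $|\mathcal U|\asymp R$.

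**Separated clusters.** For $N_0\le j\le N_0+M$, partition $\mathbb R/\mathbb Z$ into $\lceil R^{30}\rceil^j$ equal arcs, so that the partitions are nested. For $m\in\mathcal U$, let $p_j(m)$ count the indices of $\mathcal U$ whose quasimomentum lies in the same level-$j$ arc as $k_m$.

Since $1\le p_j(m)\le|\mathcal U|$, each $m$ has a level $j<N_0+M$ with $p_{j+1}(m)\ge|\mathcal U|^{-1/M}p_j(m)$. One level $j$ serves at least $|\mathcal U|/M$ indices. In each occupied arc of that level, keep only the most populated subarc of level $j+1$. Then pass to pairwise nonadjacent level-$j$ arcs that carry at least a third of the kept indices.

Put $\delta=\lceil R^{30}\rceil^{-j}$. We have obtained $O(R)$ disjoint nonempty sets $\mathcal U_l\subset\mathcal U$ with
$$\sum_l|\mathcal U_l|\gg R^{1-1/M}.\tag{14}$$
Let $\tau_l$ be the quasimomentum of one member of $\mathcal U_l$. Modulo $1$, the following hold:

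- every $k_m$ with $m\in\mathcal U_l$ is within $\delta R^{-30}$ of $\tau_l$;
- the $\tau_l$ lie outside $\Sigma$ and are at least $\delta$ apart;
- by (13), each $\tau_l$ is at least $\delta$ from every $-k_{\tilde m}$ with $\tilde m\in\mathcal G$.

**Spectral flow.** Set $\nu=\delta R^{-10}$, so that $R^{-N}\le\nu R^{-20}$. Put $n_l=n(\tau_l,\nu)$.

For $m\in\mathcal U_l$, choose $|\theta_m|\le\nu R^{-20}$ with $k_m+\theta_m\equiv\tau_l$. Then $e^{i\theta_mx}\psi_m\in\operatorname{Dom}H_{\tau_l}$, and $A(e^{i\theta_mx}\psi_m)=O(\nu R^{-19})$. By (11) and Cauchy–Schwarz, these functions span a space of dimension $|\mathcal U_l|$ that satisfies the hypotheses of Lemma 6.

The ordered eigenvalues of $H_\tau$ are continuous in $\tau$. So at least $|\mathcal U_l|-n_l$ of them take the value $\lambda$ on $[\tau_l-\zeta,\tau_l+\zeta]$, where $\zeta=\nu R^{-3}$. These intervals are disjoint, and hence
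$$\mathfrak b(\lambda)\ge\sum_l|\mathcal U_l|-\sum_ln_l.\tag{15}$$

**The signature count.** We claim that
$$|\mathcal G|+\sum_ln_l\le\#\{m:\eta_m\le R+\sqrt R\}.\tag{16}$$

Apply Lemma 7 to an $n_l$-dimensional subspace of $\mathcal E(\tau_l,\nu)$ on which $D-1$ is negative definite. The map $w\mapsto w_-$ is injective there. Its image $Z_l\subset\operatorname{Dom}H_{\tau_l}$ has dimension $n_l$, and
$$\|Az\|\ll R\nu\|z\|,\qquad\langle Dz,z\rangle\le-K\|z\|^2\qquad(z\in Z_l).$$
Consider
$$u=\sum_{m\in\mathcal G}\gamma_m\overline{\psi_m}+\sum_lz_l,\qquad z_l\in Z_l,\qquad\Gamma^2=|\gamma|^2+\sum_l\|z_l\|^2 .$$
Complex conjugation reverses the flux, so by (11) the first sum has flux at most $-2|\gamma|^2$. By (9), $J_0(z_l,z_l)\le-2\|z_l\|^2$.

Every remaining cross term involves two quasimomenta at least $\delta$ apart. By (9), it is $O(R\nu/\delta)=O(R^{-9})$ times the product of the two norms. Since $u$ has $O(R)$ summands, these terms total $O(R^{-8}\Gamma^2)$. Thus
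$$J_0(u,u)\le-\Gamma^2.\tag{17}$$

Suppose (16) fails. Then we can choose $\gamma$ and the $z_l$ with $\Gamma=1$ so that $u(0,\cdot)$ is orthogonal to every $\varphi_m$ with $\eta_m\le R+\sqrt R$.

Let $\Pi$ project onto the other transverse modes. On them, $k^2+\eta_m^2-\lambda\ge k^2+R^{3/2}$. Each summand $z$ of $u$ is quasiperiodic and satisfies $\|A_0z\|\ll\|z\|$. Therefore
$$\|\Pi z\|\ll R^{-3/2}\|z\|,\qquad\|D\Pi z\|\ll R^{-3/4}\|z\|,\qquad\|D^2\Pi z\|\ll\|z\|.$$
The trace inequality $\|g(0,\cdot)\|_{L^2(0,d)}^2\ll\|g\|(\|g\|+\|Dg\|)$ gives
$$\|\Pi z(0,\cdot)\|_{L^2(0,d)}\ll R^{-9/8}\|z\|,\qquad\|D\Pi z(0,\cdot)\|_{L^2(0,d)}\ll R^{-3/8}\|z\|.$$
The norms of the summands add up to $O(R^{1/2})$. Since $u(0,\cdot)=\Pi u(0,\cdot)$, we obtain
$$|J_0(u,u)|=|J_0(\Pi u,\Pi u)|\ll R\cdot R^{-9/8}R^{-3/8}=R^{-1/2}.$$
This contradicts (17) and proves (16).

By (2) and (16), $\sum_ln_l\ll R^{1-1/1000}$. Since $M>1000$, (14) and (15) give
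$$\mathfrak b(\lambda)\gg R^{1-1/M}=\lambda^{1/2-1/(2M)}.$$
As $M$ is arbitrary, the stated bound follows, and the spectrum contains a half-line. Only finitely many bands meet any bounded interval, so there are finitely many gaps. ∎

## 7. The cylinder

On $\mathbb R\times(\mathbb R/2d\mathbb Z)$, take $\eta_m=\xi m$ and $\varphi_m=(2d)^{-1/2}e^{i\eta_my}$ for $m\in\mathbb Z$, and integrate in $y$ over the whole circle. Call $t\in(-1,1)$ good if $|t|$ is good. Replace $\eta_m\le R+\sqrt R$ by $|\eta_m|\le R+\sqrt R$ throughout. Three further changes are needed.

1. In Lemma 2, use $\psi=e^{i(kx+\eta y)}a$ with a single doubly periodic amplitude and $L=s\partial_x+\partial_y$. The denominator at frequency $p$ is $1-e^{-2ipds}$, whose modulus is comparable to $|\sin pds|$. There are no boundary terms, and (4) holds with the Fourier coefficients of $V$ itself.
2. In Lemma 3, the pole $s_*$ may be negative. This is harmless, since $s(t)$ now takes every nonzero real value.
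3. In Lemma 7, there are two exceptional indices $\pm m_0$. Their coupling is a multiple of $\int Ve^{\pm2i\eta_{m_0}y}dy=O(1/R)$. So both components satisfy (12) with the same $V_0$, and we use the larger one.

The rest of the proof is unchanged. This completes the proof of Theorem 1. ∎
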